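\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{tcolorbox}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtcolorbox{algorithm}[1]{adjusted title={#1},fonttitle=\bfseries}

\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\CP}{\mathrm{CP}}
\newcommand{\dif}[1]{\,\mathrm{d}#1}
\newcommand{\share}{\mathsf{share}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1.~}}

\title{Optimal Tradeoffs and Fully Adaptive Hardness\\ for the Correlated Pandora's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

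\begin{document}
\maketitle

\begin{abstract}
Bansal, Huang, and Zhu (2025) gave a $4$-approximation for the Correlated Pandora's Problem against partially adaptive policies.
If the benchmark pays $C$ for opening boxes and $V$ for the volume it takes, we improve their bound $4C+4V$ to $4C+2V$, and for explicit distributions to $(\sqrt{C}+\sqrt{C+V})^2$, all up to a factor $1+\varepsilon$.
The last bound is NP-hard to improve for every ratio between $C$ and $V$.

We then show that the restriction to partially adaptive benchmarks cannot be removed.
Against fully adaptive policies, every constant ratio is NP-hard.
With $m$ scenarios, the Exponential Time Hypothesis rules out ratio $o(\log m/\log^{(j)}m)$ for every iterated logarithm $\log^{(j)}$, nearly matching the known $O(\log m)$.
Under the same hypothesis, the best polynomial-time ratio for Uniform Decision Tree with binary tests is $\Theta(\log m/\log\log m)$.
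\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\clearpage

\section{Introduction}

A city that plans a tunnel has several candidate routes.
A geological survey reveals what it would cost to dig along one route, but surveys are expensive.
The city must decide which routes to survey, and when to stop surveying and start digging.

This is an instance of the Pandora's Problem of \citet{W79}.
Each route is a box with a known opening cost and a hidden volume.
We open some boxes, take one of them, and pay the opening costs plus its volume.
When the volumes are independent, an index rule is optimal.

\head{Correlated Pandora's Problem}
Nearby routes run through the same rock, so one survey says something about the others.
\citet{CGTTZ20} therefore allowed the vector of volumes, called the \emph{scenario}, to have an arbitrary distribution.
There are two natural benchmarks.
A \emph{partially adaptive} policy fixes the order of the boxes in advance and uses its observations only to decide when to stop.
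A \emph{fully adaptive} policy also uses them to choose the next box.

\head{Connections to MSSC and UDT}
With unit costs and volumes in $\{0,\infty\}$, the problem becomes Min Sum Set Cover (MSSC), for which any ratio below $4$ is NP-hard \citep{FLT04}.
The fully adaptive version is closely tied to Uniform Decision Tree (UDT), which asks to identify a uniformly random one of $m$ hypotheses with the fewest tests in expectation.
\citet{CGMT23} proved that, with unit costs, either both problems have constant approximations or neither does.

\subsection{Previous Results for the Two Benchmarks}

Against partially adaptive policies, \citet{CGTTZ20} obtained ratio $9.22$, and \citet{GT23} obtained $4.43$.
\citet{BHZ25} reached $4$, up to a factor $1+\varepsilon$ lost in solving a convex program.
They order the boxes by \emph{Poisson Rounding}, which builds on the MSSC rounding of \citet{BBFT21}, and stop by a rule called Balanced Stopping.
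They also introduced a second rule, \emph{Delayed Activation}, and proved ratio $4.075$ for a randomized version of it with unit costs.

Two questions remain.
First, the guarantee charges a factor $4$ on both the opening cost and the volume, but the benchmark pays no volume in the hard MSSC instances.
What is the right factor on the volume?
Second, is ratio $4$, or any constant, possible against fully adaptive policies?
With only samples from the distribution it is not \citep{CGTTZ20}.
For an explicit list of $m$ scenarios, however, the known bounds were $4-\varepsilon$ and $O(\log m)$ \citep{CGMT23}.
The corresponding question for UDT goes back to \citet{CPRAM07}, who proved hardness $4-\varepsilon$.
For binary tests, Greedy has ratio $O(\log m/\log\log m)$ \citep{LLM20}.

\subsection{Our Results and Techniques}

We answer both questions.
Let $C$ and $V$ be the expected opening cost and volume of any partially adaptive policy.
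Up to a factor $1+\varepsilon$, we achieve
\[
 \frac{\gamma^2}{\gamma-1}\,C+\gamma V \qquad\text{for any } 1<\gamma\le2,
\]
and in particular $4C+2V$ (Theorem~\ref{thm:main}).
The best $\gamma$ gives ratio $(1+\sqrt\rho)^2$, where $\rho=C/(C+V)$.
This is below $4$ whenever $V>0$, and it is NP-hard to improve for every $\rho$ (Theorem~\ref{thm:tight}).
For explicit distributions our running time is polynomial in the input length, whereas the bound of \citet{BHZ25} is polynomial in the ratio of the largest to the smallest cost.

The answer to the second question is no.
Every constant ratio is NP-hard, both against fully adaptive policies and for UDT (Theorem~\ref{thm:constant}).
Under the Exponential Time Hypothesis (ETH), the $O(\log m)$ ratio against fully adaptive policies is optimal up to any fixed iterate of the logarithm (Theorem~\ref{thm:eth}).
We do not close this last gap.
For UDT with binary tests, our lower bound matches Greedy (Theorem~\ref{thm:udt}).
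Table~\ref{tab} lists the results.

\head{An Exact Formula for Delayed Activation}
Our algorithm uses the Poisson Rounding and Delayed Activation of \citet{BHZ25}, with a different relaxation and a new analysis.
The stopping time pays in expectation for all opened boxes, including the taken one.
Moreover, the expected sum of the stopping time and the taken volume has a closed form, and a pointwise bound on its integrand gives the relaxation.

\head{Hints That Are Hard to Read}
The volumes can carry a message that is cheap to read given a solution to a hard problem, and expensive to read if there is no solution.
We split the message into shares and attach them to random elements of a set cover instance.
For the tradeoff, the message says whether searching is worthwhile.
For the fully adaptive benchmark, it names the box to take.

\head{Locks from Cliques}
A nearly logarithmic gap requires each opened box to consume very little of the scenario's randomness.
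We build a lock that a $k$-clique opens with $k^2$ questions.
We then protect each question with a smaller lock, and repeat.
Long answers become rare, so a small-bias sample space of polynomial size suffices for the scenarios.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\caption{Comparison of results for explicit distributions, omitting factors $1\pm\varepsilon$}
\label{tab}
\begin{tabular}{llll}
\toprule
\textbf{Problem} & \textbf{Known upper} & \textbf{Known lower} & \textbf{This work}\\
\midrule
Partially adaptive & $4$ & $4$ at $\rho=1$ & $(1+\sqrt\rho)^2$, upper and lower\\
Fully adaptive & $O(\log m)$ & $4$ & no $o(\log m/\log^{(j)}m)$ (ETH)\\
UDT, binary tests & $O(\log m/\log\log m)$ & a constant & no $o(\log m/\log\log m)$ (ETH)\\
\bottomrule
\end{tabular}
\end{table}

\section{Preliminaries}

Let $[n]=\{1,\dots,n\}$ and $x_+=\max\{x,0\}$.
We write $\log$ for the binary logarithm and $\log^{(j)}$ for its $j$-fold iterate.

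\subsection{Correlated Pandora's Problem}

Box $i\in[n]$ has a known cost $c_i>0$ and a volume $v_i$ that is revealed when the box is opened.
The scenario $v\in[0,\infty)^n$ is drawn from a distribution $\D$.
A policy $\pi$ opens boxes one at a time and finally takes an opened box.
Let $C(\pi)$ be its expected total opening cost and $V(\pi)$ its expected taken volume.
Its \emph{objective} is $C(\pi)+V(\pi)$.
We write $c_{\min}$ and $c_{\max}$ for the extreme costs, and note that $C(\pi)\ge c_{\min}$.

In the \emph{explicit model}, the input lists $m$ scenarios and their probabilities.
In the \emph{sample model}, the algorithm receives independent samples from $\D$.
All our lower bounds are in the explicit model.
There a box can \emph{display} a message: its volume is a chosen base value plus the index of the message.

\subsection{Policies and Decision Trees}

A partially adaptive policy chooses an order of the boxes independently of the scenario, opens boxes in that order, and stops adaptively.
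A fully adaptive policy is unrestricted.

An instance of \emph{binary UDT} consists of $m$ hypotheses and a list of Boolean tests that together distinguish all pairs of hypotheses.
The goal is a decision tree that identifies the hypothesis and has minimum average depth.

A polynomial-time algorithm must produce a policy that runs in polynomial time.
We can compute its objective by running it on all $m$ scenarios, so hardness of a gap problem implies hardness of approximation.
By Markov's inequality and repetition, our lower bounds extend to randomized algorithms if we assume $\mathrm{NP}\not\subseteq\mathrm{BPP}$ and randomized ETH instead.

\section{Algorithm for the Partially Adaptive Benchmark}
\label{sec:alg}

Fix $0<\kappa\le1$ and $0<\varepsilon<1$, and let $\gamma=1+\kappa$.

\subsection{Convex Program Relaxation}

Let $g_j=c_{\min}(1+\varepsilon)^j$ for $0\le j\le L$, where $L$ is the first index with $g_L\ge\sum_i c_i$.
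Variable $x_{ij}$ stands for the event that box $i$ is completely opened by time $g_j$.
Define $X_i(t)$ to be $0$ for $t<g_0$, to be $x_{ij}$ for $g_j\le t<g_{j+1}$, and to be $1$ for $t\ge g_L$.
For a scenario $v$, let
\[
 Y_v(\theta)=\sum_{i\in[n]}X_i\Big(\frac{\theta-\kappa v_i}{\gamma}\Big),
 \qquad
 F_v(x)=\int_0^\infty\big(1-Y_v(\theta)\big)_+\dif\theta .
\]
Let $\CP$ be the optimal value of the convex program
\begin{align*}
 \text{minimize}\quad & \E_{v\sim\D}F_v(x)\\
 \text{subject to}\quad & \textstyle\sum_{i} c_ix_{ij}\le g_j && \forall j,\\
 & 0\le x_{ij}\le1,\quad x_{iL}=1 && \forall i,j.
\end{align*}
Every feasible solution satisfies $\sum_ic_iX_i(t)\le t$ for all $t\ge0$.

\begin{lemma}\label{lem:relax}
Every partially adaptive policy $\pi$ satisfies $\CP\le(1+\varepsilon)\gamma\,C(\pi)+\kappa V(\pi)$.
\end{lemma}

\begin{proof}
By averaging, assume that $\pi$ is deterministic.
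Let $t_i$ be the total cost of box $i$ and the boxes before it in the order.
Set $x_{ij}=1$ if $t_i\le g_j$, and $x_{ij}=0$ otherwise.
This is feasible, and $X_i(t)=1$ for $t\ge(1+\varepsilon)t_i$.
Hence $F_v(x)\le(1+\varepsilon)\gamma t_i+\kappa v_i$ for every $i$.
Apply this to the box $i$ that $\pi$ takes in scenario $v$, where its opening cost is at least $t_i$.
\end{proof}

The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:solve}
In the explicit model, the program can be solved in time polynomial in the input length and $1/\varepsilon$.
In the sample model, a solution of value at most $\CP+\varepsilon\gamma c_{\min}$ can be found with high probability, with time and samples polynomial in $n$, $1/\varepsilon$, and $c_{\max}/c_{\min}$.
\end{lemma}

\subsection{Poisson Rounding and Delayed Activation}

Given a feasible $x$, let $\lambda_i(\tau)=\frac{\gamma}{\tau}X_i(\frac{\tau}{\gamma})$ for $\tau>0$, and $\lambda_i(\tau)=0$ otherwise.
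Then
\begin{equation}\label{eq:rate}
 \sum_{i\in[n]}c_i\lambda_i(\tau)\le1 .
\end{equation}

\begin{algorithm}{Delayed Activation with Poisson Rounding}
\begin{enumerate}
\item Independently for each box $i$, let $\alpha_i$ be the first arrival of a Poisson process with rate $\lambda_i$.
\item Open boxes in increasing order of $\alpha_i$. Opening box $i$ reveals its \emph{activation time} $\theta_i=\alpha_i+\kappa v_i$.
\item Stop when the next arrival time exceeds a revealed activation time, or no box remains. Take the opened box with the earliest activation time.
\end{enumerate}
\end{algorithm}

This policy is partially adaptive.
Fix a scenario $v$, let $\theta^*=\min_{i\in[n]}\theta_i$, and let $i^*$ attain the minimum; ties have probability zero.
Since $\theta_i\ge\alpha_i$, the policy opens exactly the boxes with $\alpha_i\le\theta^*$, and it takes $i^*$.
Let $S(\theta)=\Pr[\theta^*\ge\theta]$.
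All expectations below are finite, because $\Pr[\alpha_i\ge\tau]=O(\tau^{-\gamma})$.

\begin{lemma}\label{lem:open}
The expected opening cost in scenario $v$ is at most $\E[\theta^*]$.
\end{lemma}

\begin{proof}
Let $\theta_{-i}=\min_{j\ne i}\theta_j$, which is independent of $\alpha_i$.
Box $i$ is opened if and only if $\alpha_i\le\theta_{-i}$.
This has probability
\[
 \int_0^\infty\lambda_i(\tau)\Pr[\alpha_i\ge\tau]\Pr[\theta_{-i}\ge\tau]\dif\tau
 \le\int_0^\infty\lambda_i(\tau)S(\tau)\dif\tau ,
\]
since $\alpha_i\ge\tau$ and $\theta_{-i}\ge\tau$ together imply $\theta^*\ge\tau$.
Multiply by $c_i$, sum over $i$, and use \eqref{eq:rate}.
\end{proof}

\begin{lemma}\label{lem:identity}
In every scenario $v$,
\[
 \E[\theta^*+v_{i^*}]=\frac\gamma\kappa\int_0^\infty S(\theta)\big(1-Y_v(\theta)\big)\dif\theta\le\frac\gamma\kappa F_v(x).
\]
\end{lemma}

\begin{proof}
The activation times are independent, and $\theta_i$ has hazard rate $\lambda_i(\theta-\kappa v_i)$ at time $\theta$.
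So the event that $i^*=i$ and $\theta^*=\theta$ has density $S(\theta)\lambda_i(\theta-\kappa v_i)$.
On this event, $\alpha_{i^*}=\theta-\kappa v_i$.
Since $\tau\lambda_i(\tau)=\gamma X_i(\tau/\gamma)$, we get
\[
 \E[\alpha_{i^*}]=\gamma\int_0^\infty S(\theta)Y_v(\theta)\dif\theta .
\]
Also $\E[\theta^*]=\int_0^\infty S(\theta)\dif\theta$ and $\theta^*+v_{i^*}=(\gamma\theta^*-\alpha_{i^*})/\kappa$.
These give the equality.
The inequality follows from $0\le S\le1$.
\end{proof}

\subsection{Proof of the Tradeoff}

\begin{theorem}\label{thm:main}
For any $1<\gamma\le2$ and $\varepsilon>0$, we can compute, within the bounds of Lemma~\ref{lem:solve}, a randomized partially adaptive policy whose objective satisfies
\begin{equation}\label{eq:main}
 \ALG\le(1+\varepsilon)\frac{\gamma^2}{\gamma-1}\,C(\pi)+\gamma V(\pi)
\end{equation}
for every partially adaptive $\pi$.
In the explicit model, we can also compute in polynomial time a policy with
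\[
 \ALG\le(1+\varepsilon)\min_\pi\Big(\sqrt{C(\pi)}+\sqrt{C(\pi)+V(\pi)}\Big)^2 ,
\]
where the minimum is over partially adaptive policies.
\end{theorem}

\begin{proof}
Lemmas~\ref{lem:open} and~\ref{lem:identity} give $\ALG\le\frac\gamma\kappa\E_vF_v(x)$.
Lemmas~\ref{lem:relax} and~\ref{lem:solve}, with $c_{\min}\le C(\pi)$, now give \eqref{eq:main} after rescaling $\varepsilon$.

For the second claim, write $C=C(\pi)$ and $V=V(\pi)$.
The expression
\[
 \frac{\gamma^2}{\kappa}C+\gamma V=2C+V+\frac C\kappa+\kappa(C+V)
\]
equals $(\sqrt C+\sqrt{C+V})^2$ at $\kappa=\sqrt{C/(C+V)}$.
This $\kappa$ lies between $c_{\min}/(c_{\min}+v_{\max})$ and $1$, where $v_{\max}$ is the largest volume in the input.
Try the polynomially many powers of $1+\varepsilon$ in this range, and keep the one that minimizes $\frac\gamma\kappa\CP$.
This loses another factor of at most $1+\varepsilon$, and we rescale again.
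\end{proof}

\section{Optimality of the Tradeoff}

\subsection{Set Systems and Hints}

We use the hardness of covering due to \citet{F98}, in the form given by \citet{FLT04}.

\begin{fact}\label{fact:cover}
For any constants $K\ge1$ and $0<\zeta\le\frac12$, given an integer $q$ and a family of sets with union $U$, it is NP-hard to distinguish the following cases.
\begin{itemize}
\item \emph{Yes:} some $q$ sets cover $U$.
\item \emph{No:} for every $0\le y\le K$, any $yq$ or fewer sets leave at least a $(1-\zeta)e^{-y}$ fraction of $U$ uncovered.
\end{itemize}
\end{fact}

The original statement bounds the fraction covered by $x\le Kq$ sets by $1-(1-1/q)^x$ plus an arbitrarily small constant.
The form above follows because instances with bounded $q$ can be solved by exhaustive search.

Let $e_1,\dots,e_r$ be independent uniform elements of $U$, where $r$ is a constant.
A \emph{probe} of a set $S$ returns all pairs $(\ell,e_\ell)$ with $e_\ell\in S$, and we say that it \emph{finds} these elements.

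To make \emph{hints} for a secret in $\mathbb Z_p$, choose shares $\sigma_1,\dots,\sigma_r\in\mathbb Z_p$ uniformly subject to their sum being the secret.
For each set $S$, a \emph{hint box} displays all triples $(\ell,e_\ell,\sigma_\ell)$ with $e_\ell\in S$.
The hint boxes of a cover reveal the secret.
\emph{Dummy hints} are the same, except that the shares are uniform and independent of each other and of everything else.

\begin{lemma}\label{lem:hint}
Suppose that any $Q$ or fewer sets leave at least a $\delta$ fraction of $U$ uncovered.
\begin{enumerate}
\item An adaptive strategy with at most $Q$ probes finds all $r$ elements with probability at most $(1-\delta)^r$.
\item If a policy opens at most $Q$ hint boxes, its runs with real and dummy hints can be coupled to agree with probability at least $1-(1-\delta)^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u\ge\delta$ be the fraction of $U$ outside the probed sets, and let $a$ be the number of elements not yet found.
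Given the history, these elements are independent and uniform in the uncovered part.
If the next probe changes $(u,a)$ to $(u',a')$, then
\[
 \E\Big[\Big(1-\frac\delta{u'}\Big)^{a'}\Big]
 =\Big(1-\frac{u'}u+\frac{u'}u\Big(1-\frac\delta{u'}\Big)\Big)^a
 =\Big(1-\frac\delta u\Big)^a .
\]
This nonnegative martingale starts at $(1-\delta)^r$ and equals $1$ when $a=0$, which proves the first claim.

For the second, generate each share when its element is found.
The first $r-1$ shares generated are independent and uniform in both runs.
So the runs agree unless all $r$ elements are found.
With dummy hints, fixing all randomness other than $e_1,\dots,e_r$ turns the policy into a probing strategy, and the first claim applies.
\end{proof}

\subsection{Power-Law Weights}

\citet{FLT04} combine copies of a set system with inverse-square weights.
We use exponent $\gamma<2$ instead, and make the tail of the distribution impossible to cover.

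Fix $0<\kappa<1$, and let $\gamma=1+\kappa$ and $z=\kappa/\gamma$.
For a large integer $J$, let $\Delta=z/J$ and
\[
 w_1=e^\gamma\Delta^{-\kappa},\qquad
 w_j=\int_{(j-1)\Delta}^{j\Delta}x^{-\gamma}\dif x\quad(2\le j\le J),\qquad
 w_0=\int_z^\infty x^{-\gamma}\dif x .
\]
Let $A=z^{-\gamma}/(\gamma^2(1-\kappa))$.
Since $\int_0^zx^{-\kappa}\dif x=\kappa^2A$, and $j\Delta\le x+\Delta$ on the $j$-th interval,
\begin{equation}\label{eq:weights}
 w_0=(1-\kappa^2)A,\qquad
 \sum_{j=1}^Jw_j\,j\Delta\le\kappa^2A+\Big(e^\gamma+\frac1\kappa\Big)\Delta^{1-\kappa}.
\end{equation}
Define $R(\tau)=\frac\gamma\kappa(\tau/\gamma)^{-\kappa}$.
The function $R(\tau)+\int_0^\tau R$ has derivative $R(\tau)(1-\kappa/\tau)$.
Evaluating it at its minimum $\tau=\kappa$ gives
\begin{equation}\label{eq:stop}
 R(\tau)+\int_0^\tau R\ \ge\ \gamma^2A\qquad\text{for all }\tau>0 .
\end{equation}

\begin{lemma}\label{lem:water}
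If $y_1,\dots,y_J\ge0$ and $\Delta\sum_jy_j\le\tau$, then $w_0+\sum_{j=1}^Jw_je^{-y_j}\ge R(\max\{\tau,\gamma\Delta\})$.
\end{lemma}

\begin{proof}
We may assume $\tau\ge\gamma\Delta$.
Let $s=\tau/\gamma\ge\Delta$.
Define $\phi(x)=s^{-\gamma}(1+\gamma\ln(s/x))$ for $x\le s$, and $\phi(x)=x^{-\gamma}$ for $x>s$.
From $e^u\ge1+u$ we get
\[
 x^{-\gamma}e^{-y}\ge\phi(x)-s^{-\gamma}y\qquad\text{for all }x>0,\ y\ge0 .
\]
Integrate this over the $j$-th interval with $y=y_j$ for each $j\ge2$, and over $[z,\infty)$ with $y=0$.
For the first interval,
\[
 w_1e^{-y_1}=\Delta s^{-\gamma}e^{\gamma+\gamma\ln(s/\Delta)-y_1}
 \ge\Delta s^{-\gamma}\Big(1+\gamma+\gamma\ln\frac s\Delta-y_1\Big)
 =\int_0^\Delta\big(\phi(x)-s^{-\gamma}y_1\big)\dif x .
\]
The total is at least $\int_0^\infty\phi-s^{-\gamma}\tau=s^{-\kappa}(1+\gamma+\frac1\kappa-\gamma)=R(\tau)$.
\end{proof}

\subsection{Proof of the Matching Lower Bound}

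\begin{theorem}\label{thm:tight}
For any $0<\rho<1$ and $\varepsilon>0$, it is NP-hard to distinguish the following cases.
\begin{itemize}
\item Some partially adaptive policy has $C\le\rho+\varepsilon$ and $V\le1-\rho+\varepsilon$.
\item Every fully adaptive policy has objective at least $(1+\sqrt\rho)^2-\varepsilon$.
\end{itemize}
\end{theorem}

\begin{proof}
Use the weights above with $\kappa=\sqrt\rho$, and let $W=\sum_{j=0}^Jw_j$.
Fix $H\ge1$ with $\int_0^HR\ge\gamma^2A$.
For small constants $\eta$ and $\zeta$, apply Fact~\ref{fact:cover} with $K=\lceil H/\min\{\Delta,\eta\}\rceil$.

A scenario has a type $j\in\{0,\dots,J\}$, drawn with probability $w_j/W$, and an independent uniform target element of $U$.
There are three kinds of boxes.
\begin{itemize}
\item A fallback box has cost $\eta$ and volume $1$.
\item For each $j\in[J]$ and each set $S$, box $(j,S)$ has cost $\Delta/q$. Its volume is $0$ if the type is $j$ and $S$ contains the target, and $2$ otherwise.
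\item Hint boxes have cost $\eta/q$ and volumes at least $2$. Their secret is one bit, which says whether the type is $0$.
\end{itemize}

\head{Yes Case}
Open the fallback box and the $q$ hint boxes of the cover.
If the type is $0$, take the fallback box.
Otherwise, open the boxes $(j,S)$ of the cover for $j=1,2,\dots$ until a zero appears.
This policy is partially adaptive.
By \eqref{eq:weights},
\[
 W\cdot C\le\kappa^2A+O(\Delta^{1-\kappa})+2\eta W,\qquad W\cdot V=(1-\kappa^2)A .
\]

\head{No Case}
Consider any policy.
If it is about to raise its opening cost above $H$, halt it and charge it $H$.
Otherwise, charge its opening cost, plus $1$ if it has seen no zero.
The charge is at most its true payment and at most $H+1$.
The halted policy opens at most $Kq$ hint boxes.
By Lemma~\ref{lem:hint} with $\delta=e^{-K}/2$, switching to dummy hints changes the expected charge by at most $(H+1)(1-\delta)^r$.

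Fix the dummy hints and the policy's coins.
Until it sees a zero, the policy follows one fixed sequence of boxes, of total cost $\bar\tau$, say.
For $\tau\le H$, suppose that the longest prefix of cost at most $\tau$ contains $y_jq$ boxes of the form $(j,S)$.
Then $\Delta\sum_jy_j\le\tau$ and $y_j\le K$.
By Lemma~\ref{lem:water}, this prefix contains no zero with probability at least $\frac{1-\zeta}WR(\max\{\tau,\gamma\Delta\})$.

If $\bar\tau\le H$, the expected charge is therefore at least $\frac{1-\zeta}W$ times
\[
 \int_0^{\bar\tau}R(\max\{\tau,\gamma\Delta\})\dif\tau+R(\max\{\bar\tau,\gamma\Delta\})
 \ \ge\ \gamma^2A-\int_0^{\gamma\Delta}R ,
\]
where we applied \eqref{eq:stop} at $\max\{\bar\tau,\gamma\Delta\}$.
If $\bar\tau>H$, integrating up to $H$ gives the same bound.
So $W$ times the objective is at least
\[
 (1-\zeta)\big(\gamma^2A-O(\Delta^{1-\kappa})\big)-W(H+1)(1-\delta)^r .
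\]

The constants in the $O(\cdot)$ terms depend only on $\kappa$.
Choose $J$ large, then $\eta$ and $\zeta$ small, and then $r$ large.
Finally, multiply all costs and volumes by $W/A$.
All these parameters are constants, so the instance has polynomial size, and rounding them to rationals has an arbitrarily small effect.
\end{proof}

It follows that \eqref{eq:main} describes all achievable pairs of coefficients, up to $\varepsilon$.

\begin{corollary}
Suppose that a polynomial-time algorithm guarantees $\ALG\le a\,C(\pi)+b\,V(\pi)$ for all partially adaptive $\pi$, with constants $a,b\ge0$.
Unless $\mathrm P=\mathrm{NP}$, we have $b>1$ and $a\ge\gamma^2/(\gamma-1)$ for $\gamma=\min\{b,2\}$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:tight} gives $a\kappa^2+b(1-\kappa^2)\ge(1+\kappa)^2$ for all $0<\kappa<1$.
Small $\kappa$ excludes $b\le1$.
Take $\kappa=b-1$ if $b<2$, and let $\kappa\to1$ otherwise.
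\end{proof}

\section{Hardness for the Fully Adaptive Benchmark}

\subsection{NP-Hardness of Every Constant Ratio}

\begin{theorem}\label{thm:constant}
It is NP-hard to approximate the optimal fully adaptive policy within any constant factor, even with unit costs and a uniform distribution.
The same holds for binary UDT.
\end{theorem}

\begin{proof}
Apply Fact~\ref{fact:cover} with a large integer $K$ and $\zeta=\frac12$.
Let $\delta=e^{-K}/2$, and choose $r$ with $(1-\delta)^r\le\frac14$.
Draw a uniform secret in $\mathbb Z_p$, where $p=4Kq$, and make hint boxes for it with volumes at least $Kq$.
For each $g\in\mathbb Z_p$, add a box with volume $0$ if $g$ is the secret and $Kq$ otherwise.
All costs are $1$.

In the Yes case, the optimum is at most $q+1$.
In the No case, $Kq$ openings find the zero with probability at most $\frac14$ under dummy hints, and hence at most $\frac12$ under real hints.
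So the optimum is at least $Kq/2$, and the gap is at least $K/4$.

\head{Binary UDT}
Apply Fact~\ref{fact:cover} with $2K$, and take $|U|$ disjoint copies of the set system.
Let $U'$ be the new universe, and let $q'=q|U|$.
In the No case, any $Kq'$ sets include at most $2Kq$ sets in at least half of the copies.
So they leave at least a $\delta=e^{-2K}/4$ fraction of $U'$ uncovered.
Choose $r$ with $(1-\delta)^r\le\frac12$.
We may assume that $U$ is large enough that $\delta|U'|\ge2$ and $q'\ge r^2+r\lceil\log|U'|\rceil$.

The hypotheses are the tuples $(e_1,\dots,e_r)\in(U')^r$.
For each set $S$ and each $I\subseteq[r]$, test $(S,I)$ asks whether $e_\ell\in S$ for some $\ell\in I$.
Test $(S,\ell,i)$ asks whether $e_\ell\in S$ and the $i$-th bit of the name of $e_\ell$ is $1$.

In the Yes case, go through the cover and test $(S,I)$, where $I$ is the set of coordinates still unknown.
After a positive outcome, test $(S,\{\ell\})$ for each $\ell\in I$, and read the bits of the elements found.
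This uses at most $q'+r^2+r\lceil\log|U'|\rceil\le2q'$ tests.

In the No case, a probe of $S$ determines every test that involves $S$.
By Lemma~\ref{lem:hint}, with probability at least $\frac12$ some $e_\ell$ lies outside the sets of the first $Kq'$ tests.
Replacing it by another uncovered element preserves all outcomes, so the hypothesis is not yet identified.
The average depth is thus at least $Kq'/2$.
\end{proof}

For UDT, no superconstant ratio is NP-hard unless ETH fails \citep{LLM20}.
To go further, we reduce from a parameterized problem.

\subsection{Locks from Cliques}

We use two standard facts.

\begin{fact}[see \citealp{IPZ01,CHKX06}]\label{fact:clique}
Under ETH, for every $d$ there is a $k$ such that $k$-Clique on $N$-vertex graphs cannot be decided in time $O(N^d)$.
\end{fact}

\begin{fact}[\citealp{NN93,AGHP92}]\label{fact:bias}
Let $Z$ and $t$ be positive integers, and let $s=2\lceil\log Z\rceil+2t+8$.
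There is a map from seeds in $\{0,1\}^s$ to $\{0,1\}^Z$, computable in time $\mathrm{poly}(Z,2^t)$, with the following property.
For a uniform seed, any $t'\le t$ given output bits take any given values with probability $(1\pm\frac1{16})2^{-t'}$.
\end{fact}

Fact~\ref{fact:bias} is a sample space with bias at most $2^{-t-4}$.
Suppose that an event is decided by adaptively reading at most $t$ bits.
Summing over the leaves of the decision tree, its probability under a random seed is within a factor $1\pm\frac1{16}$ of its probability under uniform bits.

Fix $k\ge2$ and a simple graph $G$ with $N$ vertices.
A \emph{lock of width $b$} consists of the following strings in $\{0,1\}^b$:
\begin{itemize}
\item a \emph{key};
\item a \emph{fingerprint} $h(u)$ for each vertex $u$;
\item a string $\share(f,i,j)$ for each tuple $f\in(\{0,1\}^b)^k$ and each $1\le i<j\le k$.
\end{itemize}
For each $f$, we define $\share(f,1,2)$ so that the XOR of the $\binom k2$ shares of $f$ is the key.
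The other strings are free, and we call their bits the \emph{bits of the lock}.

One interacts with a lock through questions and guesses.
\begin{itemize}
\item A \emph{vertex question} $u$ has answer $h(u)$.
\item An \emph{edge question} $(f,i,j,u,w)$, where $uw$ is an edge, has answer $\share(f,i,j)$ if $h(u)=f_i$ and $h(w)=f_j$. Otherwise its answer is $0^b$.
\item A \emph{guess} $g\in\{0,1\}^b$ learns whether $g$ is the key. A correct guess \emph{opens} the lock.
\end{itemize}
Answering a question requires reading at most $(\binom k2+2)b\le k^2b$ bits of the lock.

\begin{lemma}\label{lem:lock}
If $G$ has a $k$-clique, then $k^2$ questions determine the key, for any values of the bits.
If $G$ has no $k$-clique and the bits are uniform, then any adaptive strategy with at most $a$ questions and $a'$ guesses opens the lock with probability at most $(2a^2+a')/2^b$.
\end{lemma}

\begin{proof}
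Given a clique $u_1,\dots,u_k$, ask for the fingerprints $f_i=h(u_i)$.
Then ask $(f,i,j,u_i,u_j)$ for all $i<j$, and take the XOR of the answers.

Now suppose that there is no clique.
Compare the lock with a dummy lock, in which all shares are free and uniform.
Generate each share when it is first revealed.
In both locks it is uniform, unless it is the last share of its tuple $f$.
So the two runs can be coupled until a question reveals the last share of some $f$.

At that point, two distinct vertices mentioned in the questions must have the same fingerprint.
Otherwise, each $f_i$ would be the fingerprint of a unique mentioned vertex $u_i$, and the edge questions would show that $u_1,\dots,u_k$ is a clique.

In the dummy run, each newly mentioned vertex has a fresh uniform fingerprint.
So a collision has probability at most $\binom{2a}2 2^{-b}$.
Until the first correct guess, the dummy run does not depend on the key.
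So a correct guess has probability at most $a'2^{-b}$.
\end{proof}

\subsection{Nested Locks and Nearly Logarithmic Hardness}

\begin{theorem}\label{thm:eth}
Assume ETH, and fix $j\ge2$.
No polynomial-time algorithm approximates the optimal fully adaptive policy within a factor $o(\log m/\log^{(j)}m)$.
This holds even with unit costs, a uniform distribution, and $n\le m$ boxes.
\end{theorem}

Let $J=j-1$.
We treat $k$ and $J$ as constants, and assume that $N$ is large.
Set
\[
 t=b_0=\lceil\log N\rceil,\qquad
 b_{\ell+1}=3\lceil\log b_\ell\rceil,\qquad
 T=\Big\lfloor\frac{t}{10k^2(4J+b_J)}\Big\rfloor .
\]
Then $T=\Theta(\log N/\log^{(j)}N)$.

\head{Construction}
Locks at level $\ell\in[J]$ have width $b_\ell$, and different locks have separate bits.
Level $1$ has a single \emph{root} lock.
For each question $y$ of each lock at level $\ell<J$, there is a lock $\Lambda_y$ at level $\ell+1$.
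The boxes have unit cost and are as follows.
\begin{itemize}
\item For each $g\in\{0,1\}^{b_1}$, there is a box that is the \emph{prize} if $g$ is the root key, and has volume $T$ otherwise.
\item For each question $y$ of a lock at level $\ell<J$ and each $g\in\{0,1\}^{b_{\ell+1}}$, there is a box $(y,g)$. It displays the answer to $y$ if $g$ is the key of $\Lambda_y$, and a failure symbol otherwise.
\item For each question of a lock at level $J$, there is a box that displays its answer.
\end{itemize}
All displayed messages use volumes at least $T$.

Every width is $O(\log\log N)$, so a lock has at most $N^{2+o(1)}$ questions and bits.
Hence the number of boxes and the total number of bits are at most $Z=N^{3J}$.
Generate all bits from one seed by Fact~\ref{fact:bias}, and let the $m=2^s$ seeds be the scenarios.
Then $n\le Z\le m\le N^{9J}$.
To keep the scenarios distinct, give the prize volume $\sigma/m$ in scenario $\sigma\in\{0,\dots,m-1\}$.

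\begin{lemma}\label{lem:nested}
If $G$ has a $k$-clique, the fully adaptive optimum is at most $2k^{2J}$.
Otherwise it is at least $T/2$.
\end{lemma}

\begin{proof}
With a clique, we find the key of a lock by asking $k^2$ questions.
Before asking a question $y$ at a level below $J$, we recursively find the key of $\Lambda_y$.
Including the prize, this opens at most $1+k^2+\dots+k^{2J}\le2k^{2J}-1$ boxes, and the taken volume is below $1$.

Suppose that there is no clique, and fix a deterministic policy.
Let it stop on any history that occurs in no scenario.
Run it for at most $T$ openings, and stop it if it finds the prize.
We first analyze this run when all bits are independent and uniform.
Each opening causes at most one interaction with the locks of any given level.
If we fix all locks but one, the run becomes a strategy against the remaining lock.

\head{Few Locks Are Opened}
By Lemma~\ref{lem:lock}, the prize is found with probability at most $3T^2/t^3\le\frac1{10}$.

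Next, fix $1\le\ell<J$, and let $a=2^{\lceil\log b_\ell\rceil}$, so that $2^{b_{\ell+1}}=a^3$.
At most $T/a$ locks at level $\ell+1$ receive more than $a$ interactions.
Whether a given lock receives any interaction depends only on the other locks.
If it does, then by Lemma~\ref{lem:lock} it is opened within its first $a$ interactions with probability at most $3a^2/a^3=3/a$.
At most $T$ locks of the level receive an interaction.
So the expected number of opened locks at level $\ell+1$ is at most $4T/a\le4T/b_\ell$.
This also bounds the expected number of distinct questions answered at level $\ell$.

\head{Few Bits Are Read}
Simulate the run, reading bits only when they are needed and never twice.
Check each guess against the key bit by bit, up to the first mismatch.
Each newly read bit is a mismatch with probability $\frac12$, so a guess reads at most two new bits in expectation.
Adding the answered questions at all levels, the expected number of bits read is at most
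\[
 2T+\sum_{\ell=1}^{J-1}\frac{4T}{b_\ell}\cdot k^2b_\ell+T\cdot k^2b_J\ \le\ k^2(4J+b_J)\,T\ \le\ \frac t{10}.
\]

By Markov's inequality, with probability at least $0.8$ the run reads at most $t$ bits and misses the prize.
This event is decided by reading at most $t$ bits.
So under a random seed it has probability at least $0.8\cdot\frac{15}{16}>\frac12$.
On this event, the policy either opens at least $T$ boxes or takes a volume of at least $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eth}]
For each fixed $k$, the gap in Lemma~\ref{lem:nested} is $\Omega(\log m/\log^{(j)}m)$.
An algorithm with ratio $o(\log m/\log^{(j)}m)$ therefore decides $k$-Clique for all large $N$.
The instance is built in time $N^{O(J)}$, with an exponent that does not depend on $k$.
A polynomial running time would thus contradict Fact~\ref{fact:clique}.
\end{proof}

\subsection{Tight Hardness for Uniform Decision Tree}

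\begin{theorem}\label{thm:udt}
Under ETH, no polynomial-time algorithm approximates binary UDT within a factor $o(\log m/\log\log m)$.
\end{theorem}

Every binary tree has average depth at least $\log m$.
We therefore use a single lock, and make each question cost about $\log m$ tests.

\begin{proof}
Fix $k$, let $N$ be large, and set
\[
 t=\lceil\log N\rceil,\qquad B=2^{\lceil\log t\rceil},\qquad b=3\log B,\qquad
 a=\Big\lfloor\frac t{2k^2b}\Big\rfloor,\qquad T=\Big\lfloor\frac{aB}{10}\Big\rfloor .
\]
Take one lock of width $b$, and give each question $y$ a \emph{slot} $\nu(y)\in[B]$, described by $\log B$ bits.
A hypothesis is a pair of seeds $(\sigma,\sigma')$ from Fact~\ref{fact:bias} with $Z=N^3$.
Seed $\sigma$ generates the lock, and $\sigma'$ generates the slots.
Thus $m=2^{2s}$ and $2^{4t}\le m\le N^{17}$.
There are at most $N^{2+o(1)}$ tests, of two kinds.
\begin{itemize}
\item A \emph{slot test} $(y,\mu,i)$, with $0\le i\le b$, is positive if $\nu(y)=\mu$ and either $i=0$ or the $i$-th bit of the answer to $y$ is $1$.
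\item A \emph{key test} $(g,i)$, with $i\in[2s]$, is positive if $g$ is the key and the $i$-th bit of $(\sigma,\sigma')$ is $1$.
\end{itemize}
The key tests distinguish all pairs of hypotheses.

\head{With a Clique}
We find the slot of a question with $B$ tests and read its answer with $b$ tests.
After $k^2$ questions we know the key, and $2s$ key tests identify the hypothesis.
The depth is at most $k^2(B+b)+2s=O(k^2t)$.

\head{Without a Clique}
Fix a decision tree.
Its \emph{muted run} follows the tree for at most $T$ tests but answers every key test negatively, and stops if the required branch is missing.
The run \emph{finds} question $y$ the first time it makes a test $(y,\nu(y),\cdot)$.

Let $\mathcal E_1$ be the event that the muted run finds at least $a$ questions.
Fix $\sigma$.
The times of the first $a$ finds determine the run up to the last of them.
Indeed, at those times the tested slot is correct, and every other slot test either concerns a known slot or is negative.
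Each choice of times therefore prescribes the slots of $a$ distinct questions, which is $a\log B\le t$ bits.
By Fact~\ref{fact:bias},
\[
 \Pr[\mathcal E_1]\le2\binom TaB^{-a}\le2\Big(\frac e{10}\Big)^a=o(1).
\]

Let $\mathcal E_2$ be the event that $\mathcal E_1$ fails and the muted run makes a key test with the correct key.
Fix $\sigma'$, and cut the muted run off before its $a$-th find.
It is now a strategy against the lock with at most $a$ questions and $T$ guesses.
Whether one of the guesses is correct is decided by reading at most $ak^2b+b\le t$ bits.
By Lemma~\ref{lem:lock} and Fact~\ref{fact:bias},
\[
 \Pr[\mathcal E_2]\le2\cdot\frac{2a^2+T}{B^3}=o(1).
\]

Outside $\mathcal E_1\cup\mathcal E_2$, the first $T$ steps of the true run agree with the muted run.
They are determined by the times of fewer than $a$ finds and the answers to the questions found.
There are at most $((T+1)2^b)^a\le2^{2ab}\le2^t$ such runs.
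Each leaf identifies one hypothesis, so at most $2^t=o(m)$ of these hypotheses have depth at most $T$.
The average depth is therefore at least $(1-o(1))T$.

For fixed $k$, the gap is $\Omega(T/t)=\Omega(\log m/\log\log m)$.
The instance is built in time $N^{O(1)}$ with an absolute exponent, so Fact~\ref{fact:clique} finishes the proof.
\end{proof}

\section{Further Related Work}

\citet{BC24} survey the variants of the Pandora's Problem.
For decision trees with an arbitrary prior, logarithmic hardness is due to \citet{CPRAM07}.
\citet{S26} reviews the known bounds for decision trees, and notes that the average-case problem with uniform costs, a uniform prior, and a constant number of outcomes is the exception to logarithmic hardness.
Theorem~\ref{thm:udt} concerns this case.

\citet{S08} and \citet{KST24} proved hardness for every constant factor when minimizing the \emph{size} of a decision tree for a Boolean function.
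They amplify a gap by taking XORs of independent copies, which is related to our use of shares in Lemma~\ref{lem:hint}.
Our lock is a form of conditional disclosure of secrets \citep{GIKM00} that withstands a bounded number of adaptive questions.
Short randomized messages were used earlier to obtain parameterized inapproximability by \citet{KLM19}.

\appendix

\section{Missing Proof in Section~\ref{sec:alg}}
\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:solve}]
We have $L=O(\varepsilon^{-1}\log(2nc_{\max}/c_{\min}))$ and $g_L\le2nc_{\max}$.
For each scenario, $Y_v$ is a step function with at most $n(L+1)$ breakpoints $\gamma g_j+\kappa v_i$.
The breakpoints do not depend on $x$, and the value on each step is affine in $x$.
Adding one variable for $(1-Y_v)_+$ on each step of each scenario gives a linear program of polynomial size.
This proves the claim for the explicit model.

In the sample model, solve this linear program for the empirical distribution.
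We may assume $\E[\min_iv_i]<\infty$, since otherwise $\CP=\infty$.
The integrand of $F_v$ is $1$ before time $\kappa\min_iv_i$, and $0$ after time $\kappa\min_iv_i+\gamma g_L$.
So
\[
 G_v(x)=F_v(x)-\kappa\min_iv_i
\]
lies in $[0,\gamma g_L]$, and it is $n\gamma g_L$-Lipschitz in the maximum norm.
Replacing $F_v$ by $G_v$ does not change the minimizers.

Let $\eta=\varepsilon c_{\min}/(8ng_L)$, and take a grid of spacing at most $\eta$ in $[0,1]^{nL}$.
By Hoeffding's inequality and a union bound,
\[
 O\bigg(\Big(\frac{g_L}{\varepsilon c_{\min}}\Big)^2\Big(nL\log\frac1\eta+\log\frac1\delta\Big)\bigg)
\]
samples estimate $\E_vG_v$ within $\varepsilon\gamma c_{\min}/4$ at every grid point, with probability at least $1-\delta$.
By the Lipschitz bound, the error is then at most $\varepsilon\gamma c_{\min}/2$ at every $x$.
Hence the empirical minimizer has value at most $\CP+\varepsilon\gamma c_{\min}$.
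\end{proof}

\end{document}
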